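\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BF}{\mathbb F}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}\newcommand{\CK}{\mathcal K}\newcommand{\CX}{\mathcal X}
\newcommand{\CE}{\mathcal E}\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
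\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On twists of abelian varieties by characters of composite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n>1$ be an integer which is not a prime power. For a large class of abelian varieties over $\BQ$, of any dimension and any rank, we prove unconditionally that a positive proportion of the twists by Dirichlet characters of order $n$, ordered by conductor, have Mordell--Weil rank $0$. This applies to every elliptic curve over $\BQ$ if $n$ has at least three distinct prime factors. For $n$ odd and square-free, we also prove that an abelian variety with large Galois image gains no rational point in a positive proportion of the cyclic fields of degree $n$. The proofs need no upper bound for the residual Selmer groups.
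\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over $\BQ$ of dimension $g\geq1$. We regard a primitive Dirichlet character $\chi$ as a character of $G_\BQ$, and write $K_\chi$ for the cyclic field which it cuts out. Let $r(A,\chi)$ be the multiplicity of $\chi$ in $A(K_\chi)\otimes\BC$. It depends only on $A$ and $K_\chi$, and the conjecture of Birch and Swinnerton-Dyer predicts that it is the order of vanishing of $L(A,\chi,s)$ at $s=1$. We fix the order of $\chi$, and ask how often $r(A,\chi)=0$.

For quadratic twists of elliptic curves this is the subject of Goldfeld's conjecture. Cai, Li and Zhai \cite{CLZ} used $2$-adic congruences among twists to construct explicit infinite families of rank $0$. Smith \cite{Smith2} has since developed a general method for twists of prime power order, and a proof of Goldfeld's conjecture has been announced in \cite{OpenAI} (see \cite{BT} for the even case). For characters of a fixed order $n\geq3$, the heuristics of David--Fearnley--Kisilevsky \cite{DFK} and Mazur--Rubin \cite{MR2} suggest that almost all twists of an elliptic curve have rank $0$.

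A new difficulty arises when $n$ is not a prime power. The twists of $p$-power order all have the same reduction modulo a prime above $p$, and the methods just mentioned start from this fact. If $n$ has two prime factors, the reduction varies with $\chi$ at every prime. Its Selmer group is then an analogue of the $p$-torsion in the class group of a field of degree prime to $p$. In general, the only known bounds for the order of such a group are powers of the conductor, even on average. We shall show that this group can be handled without bounding it.

Let $\CK_n(X)$ be the set of primitive characters of exact order $n$ and conductor at most $X$. If $\sigma_0(n)$ is the number of divisors of $n$, then (see \cite{KN})
\begin{equation}\label{total}
\#\CK_n(X)\sim c_nX(\log X)^{\sigma_0(n)-2},\qquad c_n>0 .
\end{equation}

\begin{thm}\label{Main1}
Let $A$ be an abelian variety over $\BQ$. Let $n=p^am$, with $p$ prime, $a\geq1$ and $p\nmid m$. Assume one of the following:
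\begin{enumerate}
\item $m\geq2$, and $A[p]$ is an absolutely irreducible $G_\BQ$-module;
\item $m\geq3$, and $p\geq p_0(A)$, a constant depending only on $A$.
\end{enumerate}
Then
$$
\liminf_{X\to\infty}\frac{\#\{\chi\in\CK_n(X): r(A,\chi)=0\}}{\#\CK_n(X)}>0 .
$$
\end{thm}

\begin{remark}
There is no hypothesis of modularity, and none on the rank of $A(\BQ)$ or on the reduction of $A$ at $p$. For every $A$, the theorem covers a set of integers $n$ of density one. For every elliptic curve, it covers all $n$ with at least three distinct prime factors (Theorem \ref{elliptic}).
\end{remark}

\begin{remark}
The closest earlier work is that of Kriz and Nordentoft \cite{KN}, which extends \cite{FKK}. For many elliptic curves $E$ and orders $n$, they find $\gg X(\log X)^{\alpha-1}$ characters with $L(E,\chi,1)\neq0$, for some $\alpha>0$, by twisting with primes from suitable Chebotarev sets. Such twists have rank $0$ by Kato's theorem \cite{Kato}. Fischer and Nordentoft \cite{FN} treat modular abelian varieties of analytic rank $0$. The conclusion $L(E,\chi,1)\neq0$ is stronger than ours. What we gain is the full order of magnitude \eqref{total}, and the generality in $A$.
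\end{remark}

Our second theorem controls all the subfields of $K_\chi$ at once.

\begin{thm}\label{Main2}
Let $A$ be an abelian variety over $\BQ$, and let $n>1$ be odd and square-free. Assume that, for each prime $p\mid n$,
\begin{enumerate}
\item $A[p]$ is absolutely irreducible;
\item some element of $G_\BQ$ acts on $A[p]$ as $-1$.
\end{enumerate}
Then the fields $K$ with $A(K)=A(\BQ)$ have positive lower density among the cyclic fields of degree $n$, ordered by conductor.
\end{thm}

\begin{remark}
In the language of Mazur and Rubin \cite{MR1}, who produced infinitely many such fields in suitable prime power degrees, $A$ is diophantine-stable in $K$. For statistics in prime degree, see \cite{Smith2,KP}. By Duke's theorem \cite{Duke}, almost all elliptic curves over $\BQ$ satisfy our hypotheses for every such $n$.
\end{remark}

\begin{remark}
We do not prove the expected density one, nor the non-vanishing of $L(A,\chi,1)$. The proportions which the method gives are very small.
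\end{remark}

Here is the idea of the proof. For any fixed $B$, a positive proportion of the characters of order $n$ have the form $\eta\theta$, where $\eta$ has some conductor $f$, and $\theta$ has order $p^a$ and prime conductor $\ell>f^B$. Fix $\eta$ and the local behaviour of $\theta$ at the bad places. For suitable $\ell$, the residual Selmer group $\CS$ is then independent of $\theta$. A twist of positive rank gives a line in $\CS$ which lifts to characteristic zero. We show that the lifting of a given line imposes a condition on $\ell$ of density at most $\nu/\#\CS$, where $\nu$ is small. Thus $\#\CS$ cancels when we sum over the lines. The field governing one line is abelian over a field of bounded degree, and so the Chebotarev theorem is available for it when $\ell>f^B$.

The use of primes which leave the residual Selmer group unchanged is taken from Mazur and Rubin \cite{MR1}. Proposition \ref{recip} below is a form of the known principle that the first Cassels--Tate pairing has governing fields; see Stevenhagen \cite{Stevenhagen}, Smith \cite{Smith1}, and \cite{MS} for the general pairing. The new point is to apply this principle one line at a time, uniformly in the residual representation.

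\section{Selmer groups}

We fix $A$ and $n$, and allow all constants to depend on them. Let $N$ be the product of the primes which are at most $n+1$ or are bad for $A$. Let $\CX$ be the group of primitive characters $\chi$ with $\chi^n=1$ and conductor prime to $N$. These conductors are square-free.

For large $p$, the ring $\End(A)\otimes\BZ_p$ is a product of matrix rings over unramified extensions of $\BZ_p$. By Faltings \cite[Chapter VI]{FW}, for large $p$ the module $A[p]$ is semisimple, with commutant $\End(A)\otimes\BF_p$. We choose $p_0(A)\geq3g+1$ so that these statements hold for $p\geq p_0(A)$. They also hold whenever $A[p]$ is absolutely irreducible, and then $\End(A)=\BZ$.

In this section and the next, we work with the following data.
\begin{itemize}
\item A prime power $q=p^a>1$ dividing $n$, and an embedding $\overline\BQ\subset\overline\BQ_p$.
\item A square-free integer $f$ prime to $N$. We write $S$ for the set of places dividing $Nf\infty$, and $G_S$ for the Galois group of the maximal extension of $\BQ$ unramified outside $S$.
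\item A character $\eta\in\CX$ of conductor dividing $f$, whose $p$-part has order dividing $q$. We write $\eta'$ for its prime-to-$p$ part, and $m\geq1$ for the order of $\eta'$.
\item A finite Galois extension $K_0/\BQ$, unramified outside $S$, containing $\BQ(A[p],\mu_q)$ and $K_{\eta'}$.
\item A central element $\tau\in\Gal(K_0/\BQ)$ of order prime to $p$, which fixes $\mu_q$ and acts on $A[p]\otimes\eta'$ as a scalar different from $1$.
\end{itemize}
We assume that $A[p]$ is absolutely irreducible, or that $m\geq3$ and $p\geq p_0(A)$.

Put $\CO_1=\BZ_p[\mu_{qm}]$ and $R=\End(A)\otimes\CO_1$. Fix a primitive idempotent $e\in R$, so that $e=1$ in the absolutely irreducible case. Let $\zeta$ be a primitive $q$-th root of unity. Then $\CO=eRe$ is a discrete valuation ring with uniformizer $\pi=\zeta-1$. Define
$$
T=e(T_pA\otimes\CO_1)\otimes\eta,\qquad \BF=\CO/\pi,\qquad M=T/\pi T,\qquad M^*=\Hom(M,\mu_p).
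$$

\begin{lem}\label{forms}
The $\BF_p[G_\BQ]$-module $M$ is simple, with endomorphism ring $\BF$. Let $\nu$ be the number of symmetric $G_\BQ$-equivariant $\BF_p$-bilinear forms $M\times M\to\mu_p$, and put
$$
\rho=\frac{\nu}{\#\BF-1}.
$$
Then $\rho\leq2/3$. Moreover, there is $h\geq1$ such that $p^h\equiv\pm1\pmod m$ and $\rho\leq1/(p^h-1)$.
\end{lem}

\begin{proof}
The inertia groups at the primes dividing $f$ act trivially on $A[p]$ and on $\mu_p$. Their images under $\eta'$ generate $\mu_m$. So the image of $\BF_p[G_\BQ]$ in the endomorphisms of $A[p]\otimes\eta'$ contains the scalars $\BF_p(\mu_m)$, and is therefore the full commutant of $R/\pi$. Hence $\BF_p[G_\BQ]$ maps onto $\End_\BF(M)$, which proves the first assertion.

The existence of $\tau$ shows that $\#\BF\geq3$. If $\nu=1$, we define $h$ by $\#\BF=p^h$, and we are done. Otherwise let $b$ be a non-zero symmetric equivariant form. It is non-degenerate, and $b(\lambda u,v)=b(u,\lambda^*v)$ defines an automorphism $*$ of $\BF$ of order at most $2$. The equivariant forms are the $b(\lambda u,v)$ with $\lambda\in\BF$, and such a form is symmetric exactly when $\lambda=\lambda^*$. The action of inertia gives $\lambda\lambda^*=1$ for $\lambda\in\mu_m$.

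Suppose that $*$ is trivial. Then $m\leq2$, so $A[p]$ is absolutely irreducible, $\BF=\BF_p$, and $p$ is odd. A polarization pairing on $T_pA$, divided by a suitable power of $p$, gives a non-zero alternating equivariant form on $M$. This form is a multiple of $b$, which is impossible. Thus $*$ has order $2$. We then have $\#\BF=p^{2h}$, $\nu=p^h$ and $m\mid p^h+1$, and both bounds follow.
\end{proof}

Let $U=\BZ[1/Nf]^\times$, and put
$$
K_S=\BQ(\mu_q,U^{1/q}),\qquad L_0=K_0K_S .
$$

\begin{lem}\label{Sah}
Restriction to $G_{L_0}$ is injective on $H^1(\BQ,M)$ and on $H^1(\BQ,M^*)$.
\end{lem}

\begin{proof}
The group $\Gal(K_S/\BQ(\mu_q))$ is killed by $q$. So a suitable power of a lift of $\tau$ to $L_0$ equals $\tau$ on $K_0$ and is trivial on $K_S$. This element is central in $\Gal(L_0/\BQ)$, and has no non-zero fixed vector in $M$ or $M^*$. By Sah's lemma, $H^1(L_0/\BQ,M)=H^1(L_0/\BQ,M^*)=0$.
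\end{proof}

We call a prime $\ell\notin S$ \emph{admissible} if its Frobenius in $\Gal(K_0/\BQ)$ is $\tau$. Then $\ell\equiv1\pmod q$, and Frobenius has no non-zero fixed vector in $M$ or $M^*$. Local duality and the Euler characteristic formula give
\begin{equation}\label{silent}
H^1(\BQ_\ell,M)=0 .
\end{equation}
Let $\fL$ be a prime of $\overline\BQ$ above $\ell$, which we also call admissible, and let $\sigma_\fL\in G_S$ be its Frobenius. We define a Dirichlet character $\theta_\fL$ of order $q$ and conductor $\ell$ by
$$
\theta_\fL(b)\equiv b^{(\ell-1)/q}\pmod\fL .
$$
For $s\in G_\BQ$ we have $\theta_{s\fL}=s\circ\theta_\fL$. So, as $s$ varies, $\theta_{s\fL}$ is uniformly distributed among the $\varphi(q)$ characters of order $q$ modulo $\ell$.

We call $\kappa=\sigma_\fL|_{K_S}$ the \emph{type} of $\fL$. For $u\in U$ we have $\theta_\fL(u)=\sigma_\fL(u^{1/q})/u^{1/q}$. Hence the type determines the restriction of $\theta_\fL$ to $G_{\BQ_v}$ for every $v\in S$.

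Put $T_\fL=T\otimes\theta_\fL$, so that $T_\fL/\pi=M$. Let $\CF_p\subset H^1(\BQ_p,T_\fL)$ be the inverse image of the Bloch--Kato subspace $H^1_f(\BQ_p,T_\fL[1/p])$. For the other $v\in S$ let $\CF_v=H^1(\BQ_v,T_\fL)$. In each case $H^1(\BQ_v,T_\fL)/\CF_v$ is torsion-free. Let $\CL_v\cong\CF_v/\pi\CF_v$ be the image of $\CF_v$ in $H^1(\BQ_v,M)$. Define
\begin{align*}
\Sel(T_\fL)&=\{c\in H^1(G_{S\cup\{\ell\}},T_\fL): c_p\in\CF_p\},\\
\CS_\kappa&=\{x\in H^1(G_S,M): x_v\in\CL_v\text{ for all }v\in S\},\\
\CS^*_\kappa&=\{y\in H^1(G_S,M^*): y_v\in\CL_v^\perp\text{ for all }v\in S\}.
\end{align*}
The last two groups are finite, and depend on $\fL$ only through its type $\kappa$.

\begin{lem}\label{balance}
We have $\#\CS_\kappa=\#\CS_\kappa^*$.
\end{lem}

\begin{proof}
Neither $M$ nor $M^*$ has a non-zero $G_\BQ$-invariant. By the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}, with dimensions taken over $\BF$,
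$$
\dim\CS_\kappa-\dim\CS_\kappa^*=\sum_{v\in S}\bigl(\dim\CL_v-\dim H^0(\BQ_v,M)\bigr).
$$
Now $\dim\CL_v=\rank_\CO\CF_v+\dim\CF_v[\pi]$. Also $\CF_v[\pi]=H^1(\BQ_v,T_\fL)[\pi]$ is the cokernel of the injection $H^0(\BQ_v,T_\fL)/\pi\to H^0(\BQ_v,M)$. So the term at $v$ equals
$$
\rank_\CO\CF_v-\rank_\CO H^0(\BQ_v,T_\fL).
$$
Over a finite extension of $\BQ_v$, with $v$ finite, both $A$ and its dual have finite torsion. Hence $H^0(\BQ_v,T_\fL)=0$ for finite $v$, and $\CF_v$ is finite for $v\neq p$.

Let $t$ be the dimension of $e(\Lie A\otimes_\BQ\CO_1[1/p])$ over $\CO[1/p]$. The description of $H^1_f$ by local points \cite[Example 3.11]{BK}, together with the logarithm and the normal basis theorem, shows that the term at $p$ is $t$. The eigenspaces of complex conjugation on $H_1(A(\BC),\BR)=\Lie A\otimes\BC$ are $\Lie A\otimes\BR$ and $\Lie A\otimes i\BR$. So each eigenspace on $H_1(A(\BC),\BQ)$ is isomorphic to $\Lie A$ as an $\End(A)$-module, and the term at $\infty$ is $-t$.
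\end{proof}

We say that $x\in\CS_\kappa$ \emph{lifts for $\fL$} if $\fL$ is admissible of type $\kappa$, and $x$ is the reduction of an element of $\Sel(T_\fL)$. The classes which lift for $\fL$ form an $\BF$-subspace.

\begin{lem}\label{reduce}
If $\fL$ is admissible of type $\kappa$ and $\Sel(T_\fL)\neq0$, then some non-zero $x\in\CS_\kappa$ lifts for $\fL$.
\end{lem}

\begin{proof}
The module $\Sel(T_\fL)$ is finitely generated, so it has an element $c\notin\pi\Sel(T_\fL)$. Since the quotient $H^1(G_{S\cup\{\ell\}},T_\fL)/\Sel(T_\fL)$ is torsion-free, the reduction $x$ of $c$ is not zero. It satisfies the local conditions at $S$, and it is unramified at $\ell$ by \eqref{silent}.
\end{proof}

\section{Congruences between two twists}

In this section we fix a type $\kappa$ and a non-zero class $x\in\CS_\kappa$, and we find a condition satisfied by all the $\fL$ for which $x$ lifts. We write $\mu_p$ additively.

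Choose a cocycle on $G_S$ representing $x$, again denoted by $x$. Let $W=M\oplus\BF_p$, with the action $s(u,j)=(su+jx(s),j)$, and let $D=\Hom(W,\mu_p)$. We have non-split exact sequences
$$
0\to M\to W\to\BF_p\to0,\qquad 0\to\mu_p\to D\to M^*\to0 .
$$
As $M^*$ is simple, every non-zero submodule of $D$ contains $\mu_p$.

The obstruction to lifting $y\in\CS^*_\kappa$ to $H^1(G_S,D)$ is $\pm x\cup y\in H^2(G_S,\mu_p)$. This class is trivial at each $v\in S$. It is therefore zero, because $\BZ[1/Nf]$ has trivial class group. So we may choose an $\BF_p$-linear map $y\mapsto\tilde y$ from $\CS_\kappa^*$ to the cocycles $Z^1(G_S,D)$, with $\tilde y$ lifting $y$.

Suppose that $\sigma\in G_S$ restricts to $\tau$ on $K_0$. Then $\sigma-1$ kills $\mu_p$ and is bijective on $M^*$, whence $D=\mu_p\oplus(\sigma-1)D$. Let $\pr_\sigma$ be the projection onto $\mu_p$. We define
$$
\Lambda_x(\sigma)\in\Hom(\CS_\kappa^*,\mu_p),\qquad \Lambda_x(\sigma)(y)=\pr_\sigma\tilde y(\sigma).
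$$

\begin{prop}\label{recip}
If $x$ lifts for both $\fL$ and $\fL'$, then $\Lambda_x(\sigma_\fL)=\Lambda_x(\sigma_{\fL'})$.
\end{prop}

\begin{proof}
Let $\ell,\ell'$ be the primes below $\fL,\fL'$. Put $\zeta_p=\zeta^{q/p}$, and define $\psi:G_\BQ\to\BF_p$ by $\theta_\fL^{q/p}=\zeta_p^{\psi}$. Then $\theta_\fL\equiv1+\pi\psi\pmod{\pi^2}$. Define $\psi'$ in the same way from $\fL'$, and put $\alpha=\psi-\psi'$.

Represent the two lifts by cocycles $c,c'$ which both reduce to the cocycle $x$. We regard them as functions $G_\BQ\to T$, and let $z:G_\BQ\to M$ be the reduction of $(c-c')/\pi$. Subtracting the two cocycle identities gives
$$
z(st)=z(s)+sz(t)+\alpha(s)\,sx(t).
$$
Hence the function $w=\alpha x-z$ satisfies $w(st)=w(s)+sw(t)+\alpha(t)x(s)$. This says that $\xi=(w,\alpha)$ is a cocycle with values in $W$. For $y\in\CS_\kappa^*$, global reciprocity gives
\begin{equation}\label{sum}
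\sum_v\inv_v(\xi\cup\tilde y)=0,
\end{equation}
where we identify the $p$-torsion of $\BQ/\BZ$ with $\BF_p$.

Outside $S\cup\{\ell,\ell'\}$ both classes are unramified, so the invariant is zero. Let $v\in S$. The characters $\theta_\fL$ and $\theta_{\fL'}$ agree on $G_{\BQ_v}$. Thus $\alpha$ vanishes there, and $(c-c')/\pi$ restricts to a cocycle. Its class lies in $\CF_v$, since $\pi$ times it does. Therefore $\xi_v$ is the image of $-z_v\in\CL_v$, and the invariant is that of $-z_v\cup y_v$, which is zero.

On the decomposition group of $\fL$, the module $D$ is $\mu_p\oplus M^*$, and $H^1(\BQ_\ell,M^*)=0$ by \eqref{silent} and duality. So $\tilde y_\ell$ is the image of a unique class $u\in H^1(\BQ_\ell,\mu_p)$. This class is unramified, $u(\sigma_\fL)=\Lambda_x(\sigma_\fL)(y)$, and the term at $\ell$ is $\inv_\ell(\alpha\cup u)$. Define $u'$ at $\ell'$ similarly. Two unramified classes pair to zero. So, whether or not $\ell=\ell'$, equation \eqref{sum} becomes
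$$
\inv_\ell(\psi\cup u)=\inv_{\ell'}(\psi'\cup u').
$$
Finally, $u$ is the Kummer class of some $b\in\BZ_\ell^\times$. Then $u(\sigma_\fL)\equiv b^{(\ell-1)/p}\pmod\fL$, that is, $u(\sigma_\fL)=\zeta_p^{\psi(b)}$. By local class field theory, $\inv_\ell(\psi\cup u)=\pm\psi(b)$, with a sign which depends only on normalizations. The same holds at $\ell'$. We conclude that $u(\sigma_\fL)=u'(\sigma_{\fL'})$.
\end{proof}

We next show that $\Lambda_x$ takes each of its values rarely. Let $\vol$ be the Haar probability measure on $G_S$, and put
$$
P_\kappa=\{\sigma\in G_S:\ \sigma|_{K_0}=\tau,\ \sigma|_{K_S}=\kappa\}.
$$

\begin{prop}\label{fibre}
Every fibre of $\Lambda_x$ on $P_\kappa$ has volume at most $\nu\vol(P_\kappa)/\#\CS_\kappa$.
\end{prop}

\begin{proof}
By Lemmas \ref{forms} and \ref{Sah}, the restriction of $x$ to $G_{L_0}$ is an equivariant homomorphism onto $M$. Let $G_L$ be its kernel. It acts trivially on $D$, so each $\tilde y$ restricts to an equivariant homomorphism $G_L\to D$. For $\sigma\in P_\kappa$ and $s\in G_L$, we have $s\sigma\in P_\kappa$ and
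$$
\Lambda_x(s\sigma)(y)=\Lambda_x(\sigma)(y)+\pr_\sigma\tilde y(s).
$$
Thus, on $G_L\sigma$, the function $\Lambda_x$ is uniformly distributed on a coset of a subgroup of $\Hom(\CS_\kappa^*,\mu_p)$. The annihilator of this subgroup is
$$
\mathcal Y=\{y\in\CS_\kappa^*:\ \pr_\sigma\tilde y(G_L)=0\}.
$$
By Lemma \ref{balance}, it suffices to prove that $\#\mathcal Y\leq\nu$.

Let $y\in\mathcal Y$. The submodule $\tilde y(G_L)$ of $D$ does not contain $\mu_p$, so it is zero. Hence the restriction of $\tilde y$ to $G_{L_0}$ factors through the abelian group $G_{L_0}/G_L\cong M$. In particular, there is an equivariant bilinear form $b_y$ on $M$ with
$$
b_y(x(s),x(t))=y(t)(x(s))\qquad(s,t\in G_{L_0}).
$$
The map $y\mapsto b_y$ is injective by Lemma \ref{Sah}. Let $\epsilon(s)$ be the value of $\tilde y(s)$ at $(0,1)\in W$. The cocycle identity gives
$$
\epsilon(st)=\epsilon(s)+\epsilon(t)-b_y(x(s),x(t))\qquad(s,t\in G_{L_0}).
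$$
Since $\epsilon(st)=\epsilon(ts)$, the form $b_y$ is symmetric. Therefore $\#\mathcal Y\leq\nu$.
\end{proof}

\begin{lem}\label{field}
The fibres of $\Lambda_x$ on $P_\kappa$ are inverse images of subsets of a finite quotient $\Gal(\Omega/\BQ)$ of $G_S$, which has an abelian normal subgroup killed by $q$ and of index at most $[K_0:\BQ]\,\#M$.
\end{lem}

\begin{proof}
Let $K_1=K_0\BQ(W)$, so that $[K_1:K_0]\leq\#M$. Each $\tilde y$ restricts to an equivariant homomorphism $G_{K_1}\to D$. Take for $\Omega$ the compositum of $K_1K_S$ and the fixed fields of their kernels. It is Galois over $\BQ$, and $\Gal(\Omega/K_1)$ is abelian and killed by $q$.
\end{proof}

\section{Primes in the governing fields}

We need the Chebotarev theorem for the fields of Lemma \ref{field}, for primes as small as a fixed power of $f$. We use three known results.

The first is the abelian case of a theorem of Thorner and Zaman \cite[Theorem 1.4]{TZ}. Let $k$ be a number field of bounded degree and discriminant $D_k$, and let $H$ be the Galois group of a finite abelian extension of $k$. Let $Q\geq2$ bound $|D_k|$ and the norms of the conductors of all the characters of $H$. For $X\geq Q^{c_1}$, the number of unramified primes of $k$ of norm at most $X$ with a given Artin symbol is
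\begin{equation}\label{TZ}
\frac{\Li(X)-\vartheta\Li(X^\beta)}{\#H}\Bigl(1+O\bigl(e^{-c_2\log X/\log Q}+e^{-c_2\sqrt{\log X}}\bigr)\Bigr).
\end{equation}
Here the constants depend only on the bound for the degree. Either $\vartheta=0$, or $\vartheta=\pm1$ and $\beta\in(1/2,1)$ is a zero of the $L$-function of a real character of $H$.

The second is due to Stark \cite[Lemma 8]{Stark}. If $k$ has degree $d>1$, and $\zeta_k$ has a real zero $\beta$ with $1-(4\,d!\log|D_k|)^{-1}\leq\beta<1$, then $\beta$ is a zero of the zeta function of a quadratic subfield of $k$.

The third is Page's theorem \cite[Chapter 14]{Davenport}. There is $c_3>0$ such that, for $Z\geq3$, at most one primitive quadratic character of conductor at most $Z$ has an $L$-function with a real zero greater than $1-c_3/\log Z$.

We apply Page's theorem with $Z=8NY$. If the exceptional character exists, let $\Delta(Y)$ be the part of its conductor which is prime to $N$. Otherwise let $\Delta(Y)$ be any prime greater than $NY$. Then $\Delta(Y)$ is square-free, and $\Delta(Y)\to\infty$ with $Y$, because a fixed character is not exceptional for large $Y$.

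\begin{prop}\label{cheb}
Given $J\geq2$ and $\delta>0$, there is $B\geq2$ such that the following holds for all large $Y$. Let $f\leq Y$ with $\Delta(Y)\nmid f$. Let $\Omega/\BQ$ be a finite Galois extension, unramified outside $Nf\infty$, whose group $\Gamma$ has an abelian normal subgroup $\Gamma_1$ of index and exponent at most $J$. Then, for every conjugacy class $C\subset\Gamma$ and every $X\geq Y^B$, the number $\pi_C(X)$ of primes $\ell\leq X$, $\ell\nmid Nf$, with Frobenius in $C$ satisfies
$$
\Bigl|\frac{\#\Gamma}{\#C}\,\pi_C(X)-\Li(X)\Bigr|\leq\delta\Li(X).
$$
\end{prop}

\begin{proof}
Take $\gamma\in C$, let $\Gamma_2=\langle\gamma\rangle\Gamma_1$, and let $k$ be the fixed field of $\Gamma_2$. Then $[k:\BQ]\leq J$. The commutator subgroup of $\Gamma_2$ is $[\gamma,\Gamma_1]$, and the class of $\gamma$ in $\Gamma_2$ is a full coset of it. Let $H=\Gamma_2/[\gamma,\Gamma_1]$. Inducing the characteristic function of this coset to $\Gamma$ gives
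$$
\frac{\#\Gamma}{\#C}\,\pi_C(X)=\#H\cdot\pi_\gamma^{(1)}(X),
$$
where $\pi^{(1)}_\gamma(X)$ counts the primes of $k$ of degree one, prime to $Nf$ and of norm at most $X$, whose Artin symbol in $H$ is $\gamma$.

A character of $H$ has order at most $J^2$. So it cuts out a field of degree at most $J^3$ over $\BQ$, unramified outside $Nf\infty$. The exponent of a prime in the discriminant of a number field is bounded in terms of the degree. Hence these fields have discriminant $Y^{O(1)}$, and we may take $Q=Y^{O(1)}$ in \eqref{TZ}. Summing the trivial bound for ray class numbers over the moduli of norm at most $Q$, we also get $\#H\leq Y^{O(1)}$. The primes counted in \eqref{TZ} but not in $\pi_\gamma^{(1)}(X)$ number $O(\sqrt X)$. Thus
$$
\#H\cdot\pi_\gamma^{(1)}(X)=\Li(X)\Bigl(1+O\bigl(|\vartheta|X^{\beta-1}+e^{-c_4B}+e^{-c_2\sqrt{\log X}}\bigr)\Bigr)+O\bigl(Y^{O(1)}\sqrt X\bigr).
$$

Suppose that $\vartheta\neq0$. Then $\beta$ is a zero of the zeta function of a subfield of $\Omega$ of degree at most $2J$. By Stark's lemma, either $1-\beta\gg1/\log Y$, or $\beta$ is a zero of the $L$-function of a quadratic character of conductor dividing $8Nf$. This character is not the exceptional one, since $\Delta(Y)\nmid f$. So $1-\beta\gg1/\log Y$ in both cases, and $X^{\beta-1}\leq e^{-c_5B}$. The proposition follows on taking $B$ large.
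\end{proof}

\section{Rank zero results}

We now combine the last three sections. The following estimate is the main step in the proofs of both theorems.

\begin{thm}\label{oneprime}
Given $J_0\geq2$ and $\delta>0$, there is $B\geq2$ such that the following holds for all large $Y$ and all $X\geq Y^B$. Take data as in Section 2, with $f\leq Y$, $\Delta(Y)\nmid f$ and $[K_0:\BQ]\leq J_0$. Let $\Theta(X)$ be the set of characters of order $q$ whose conductor is an admissible prime $\ell\leq X$, and put
$$
V(X)=\frac{\varphi(q)\Li(X)}{[K_0:\BQ]}.
$$
Then $\#\Theta(X)\geq(1-\delta)V(X)$, and
$$
\#\{\theta\in\Theta(X):\ \Sel(T\otimes\theta)\neq0\}\leq(1+\delta)\rho\,V(X).
$$
\end{thm}

\begin{proof}
The first assertion is Proposition \ref{cheb} for $K_0$.

For each type $\kappa$, choose one generator $x$ of each line in $\CS_\kappa$. If $x$ lifts for some $\fL$, let $Z_{\kappa,x}\subset P_\kappa$ be the fibre of $\Lambda_x$ containing $\sigma_\fL$. By Proposition \ref{recip}, it does not depend on $\fL$. If $x$ never lifts, let $Z_{\kappa,x}$ be empty. Proposition \ref{fibre} gives
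\begin{equation}\label{volume}
\sum_{\kappa,x}\vol(Z_{\kappa,x})\leq\sum_\kappa\frac{\#\CS_\kappa-1}{\#\BF-1}\cdot\frac{\nu\vol(P_\kappa)}{\#\CS_\kappa}\leq\frac{\rho}{[K_0:\BQ]}.
\end{equation}

By Lemma \ref{reduce}, if $\Sel(T_\fL)\neq0$ then $\sigma_\fL$ lies in some $Z_{\kappa,x}$. Fix an admissible $\ell$ and a prime $\fL$ above it. Since $\theta_{s\fL}$ is uniformly distributed, the number of $\theta$ of order $q$ modulo $\ell$ with $\Sel(T\otimes\theta)\neq0$ is at most
$$
\varphi(q)\sum_{\kappa,x}\vol\{s\in G_S:\ s\sigma_\fL s^{-1}\in Z_{\kappa,x}\}.
$$
For each pair $(\kappa,x)$, view $Z_{\kappa,x}$ as a subset of the group $\Gal(\Omega/\BQ)$ of Lemma \ref{field}. The corresponding term is $\#(Z_{\kappa,x}\cap C)/\#C$, where $C$ is the Frobenius class of $\ell$. As $\#M$ is bounded in terms of $A$ and $n$, Proposition \ref{cheb} applies to all these fields with the same $B$. It shows that the sum of this term over $\ell\leq X$ is at most $(1+\delta)\vol(Z_{\kappa,x})\Li(X)$. Now sum over $(\kappa,x)$, and use \eqref{volume}.
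\end{proof}

Put $r=\sigma_0(n)-1$. The Dirichlet series counting $\CX$ by conductor is
$$
\prod_{v\nmid N}\bigl(1+(\gcd(n,v-1)-1)v^{-s}\bigr),
$$
and $\gcd(n,v-1)-1$ has mean value $r$ on the primes $v$. By Delange's Tauberian theorem, $\CX$ has $\asymp X(\log X)^{r-1}$ elements of conductor at most $X$. The same count for the proper divisors of $n$ shows that almost all of them have exact order $n$. By \eqref{total}, a subset of $\CX$ of positive lower density therefore contains a positive proportion of $\CK_n(X)$.

\begin{lem}\label{count}
Let $\CE,\CE'\subset\CX$, and suppose that $\CE$ has positive lower density. Suppose that there are $B\geq2$ and $c>0$ with the following property for all large $Y$: whenever $\eta\in\CE$ has conductor $f\leq Y$ with $\Delta(Y)\nmid f$, and $Z\geq Y^B$, there are at least $cZ/\log Z$ characters $\theta\in\CX$ of prime conductor $\ell\leq Z$ with $\eta\theta\in\CE'$. Then $\CE'$ has positive lower density.
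\end{lem}

\begin{proof}
Let $X$ be large, and put $Y=X^{1/(B+1)}$. For each $\eta$ as in the statement, take $Z=X/f\geq Y^B$. Discarding the $O(Y)$ characters $\theta$ with $\ell\leq Y$, we are left with $\gg X/(f\log X)$ of them. The products $\eta\theta$ have conductor at most $X$. They are all distinct, because $\ell$ is the only prime factor of the conductor which exceeds $Y$.

By partial summation, the sum of $1/f$ over the $\eta\in\CE$ with $f\leq Y$ is $\gg(\log Y)^r$. Those with $f$ divisible by $\Delta=\Delta(Y)$ contribute
$$
\ll n^{\omega(\Delta)}\Delta^{-1}(\log Y)^r=o\bigl((\log Y)^r\bigr),
$$
where $\omega(\Delta)$ is the number of prime factors of $\Delta$. So $\CE'$ has $\gg X(\log X)^{r-1}$ elements of conductor at most $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Let $q=p^a$. Let $\CE$ be the set of $\eta\in\CX$ whose prime-to-$p$ part $\eta'$ has order $m$. It has density one. Take $\eta\in\CE$, of conductor $f$, and put $K_0=\BQ(A[p],\mu_q)K_{\eta'}$. This field has bounded degree. Let $\tau$ be an element of an inertia group at a prime dividing $f$, with $\eta'(\tau)\neq1$. It is trivial on $\BQ(A[p],\mu_q)$. Hence it is central in $\Gal(K_0/\BQ)$, it has order dividing $m$, and we have data as in Section 2.

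Write $1\in R$ as a sum of orthogonal primitive idempotents, and apply Theorem \ref{oneprime} to each of them. In case (1) there is one idempotent. In case (2) there are at most $2g$, each with $\rho\leq1/(p-1)\leq1/(3g)$. So, by Lemma \ref{forms}, the sum of the numbers $\rho$ is at most $2/3$ in both cases. Take $\delta=1/10$. In the range of Theorem \ref{oneprime}, we find at least $V(Z)/6$ characters $\theta\in\Theta(Z)$ for which all the groups $\Sel(T\otimes\theta)$ vanish.

For such a $\theta$, put $\chi=\eta\theta$. The Kummer map embeds the $\chi^{-1}$-eigenspace of $A(K_\chi)\otimes\CO_1[1/p]$ in the sum of the spaces $\Sel(T\otimes\theta)[1/p]$. Hence $r(A,\chi)=r(A,\chi^{-1})=0$. The theorem now follows from Lemma \ref{count}, with $\CE'=\{\chi\in\CX:r(A,\chi)=0\}$.
\end{proof}

\section{Diophantine stability}

To prove Theorem \ref{Main2}, we adjoin one large prime to the conductor for each prime factor of $n$. A single prime must then serve several characters, and we need the following inequality.

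\begin{lem}\label{numbers}
Let $p$ be an odd prime. Let $m$ run over the odd square-free positive integers whose prime factors are less than $p$. For each $m$, let $h(m)\geq1$ satisfy $p^{h(m)}\equiv\pm1\pmod m$. Then
$$
\sum_m\frac1{p^{h(m)}-1}\leq\frac{19}{20}.
$$
\end{lem}

\begin{proof}
For $p=3,5,7$ there are $1,2,4$ values of $m$, so the sum is at most $2/3$. An even positive integer $t$ has at most $\sigma_0(t)/2\leq\sqrt t$ odd divisors. So at most $\sqrt{p^h-1}+\sqrt{p^h+1}\leq2p^{h/2}$ values of $m$ have $h(m)=h$. For $p\geq11$, the sum is therefore at most
$$
\sum_{h\geq1}\frac{2p^{h/2}}{p^h-1}\leq\frac{2p}{(p-1)(\sqrt p-1)}\leq\frac{22}{10(\sqrt{11}-1)}<\frac{19}{20}.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Write $n=p_1\cdots p_k$ with $p_1<\dots<p_k$, and put $n_j=p_1\cdots p_j$. For $\chi\in\CX$ and $d\mid n$, let $\chi_d$ be the component of $\chi$ of order dividing $d$. Let $\CE_j$ be the set of $\chi\in\CX$ such that, for every divisor $d>1$ of $n_j$, the character $\chi_d$ has order $d$ and $r(A,\chi_d)=0$. We prove by induction that $\CE_j$ has positive lower density. This is clear for $\CE_0=\CX$.

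Let $q=p=p_j$, and let $\eta\in\CE_{j-1}$ have conductor $f$. Let $K'$ be the field cut out by $\eta_{n_{j-1}}$. It is linearly disjoint from $\BQ(A[p])$, since no prime ramifies in both. Put $K_0=\BQ(A[p])K'$. Let $\tau\in\Gal(K_0/\BQ)$ act as $-1$ on $A[p]$ and trivially on $K'$. It is central of order $2$. Since $A[p]$ has a non-zero equivariant alternating form with values in $\mu_p$, the field $K_0$ contains $\mu_p$, and $\tau$ fixes $\mu_p$.

For each $m\mid n_{j-1}$, apply Theorem \ref{oneprime} to the character $\eta_{pm}$, with these $f$, $K_0$ and $\tau$. The set $\Theta(Z)$ is the same for every $m$. By Lemmas \ref{forms} and \ref{numbers}, the sum of the numbers $\rho$ is at most $19/20$. Take $\delta=1/100$. In the range of Theorem \ref{oneprime}, at least $V(Z)/40$ characters $\theta\in\Theta(Z)$ then satisfy $r(A,\eta_{pm}\theta)=0$ for every $m\mid n_{j-1}$. Multiplication by $\theta$ does not change the components of order prime to $p$, so $\eta\theta\in\CE_j$. Lemma \ref{count} completes the induction.

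Now let $\chi\in\CE_k$, and put $K=K_\chi$. Every non-trivial character of $\Gal(K/\BQ)$ cuts out the same field as some $\chi_d$. Hence $A(K)$ and $A(\BQ)$ have the same rank. Let $P\in A(K)$, and let $s$ belong to the inertia group of a ramified prime $v$. Then $sP-P$ is a torsion point which reduces to zero at the primes above $v$. But $A$ has good reduction at $v$, and the ramification index is at most $n<v-1$. So the kernel of reduction is torsion-free, and $sP=P$. The inertia groups generate $\Gal(K/\BQ)$, whence $P\in A(\BQ)$. Each cyclic field of degree $n$ corresponds to $\varphi(n)$ characters of the same conductor, and the theorem follows.
\end{proof}

\section{Applications}

\subsection{Elliptic curves}

For elliptic curves, the classification of rational isogenies leaves few exceptions to hypothesis (1) of Theorem \ref{Main1}.

\begin{thm}\label{elliptic}
Let $E$ be any elliptic curve over $\BQ$. Suppose that $n$ has at least three distinct prime factors, or that it has exactly two, one of which is not in
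$$
\{2,3,5,7,11,13,17,19,37,43,67,163\}.
$$
Then $r(E,\chi)=0$ for a positive proportion of the characters $\chi$ of order $n$.
\end{thm}

\begin{proof}
We must find $p\mid n$ with $E[p]$ absolutely irreducible. For odd $p$, complex conjugation has distinct eigenvalues on $E[p]$, so this fails only if $E$ has a rational $p$-isogeny. The second case is therefore a consequence of Mazur's theorem \cite{Mazur}.

Suppose that absolute irreducibility fails at three primes. By \cite{Mazur,Kenku}, the degree of a rational cyclic isogeny is at most $19$, or is one of $21,25,27,37,43,67,163$. So one of the three primes is $2$, the product of the other two is $15$ or $21$, and $E$ has no rational $2$-isogeny. The image of Galois on $E[2]$ is then cyclic of order $3$. Thus the discriminant of $E$ is a square, and $j(E)\geq1728$. But the eight rational $j$-invariants with a cyclic isogeny of degree $15$ or $21$ are all less than $1728$ (see the tables in \cite{LR}). This contradiction proves the first case.
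\end{proof}

\subsection{Two examples}

The curve $X_0(14)$, whose quadratic twists are studied in \cite{CLZ}, has no rational isogeny of prime degree $p\geq5$. Theorem \ref{Main1} applies to it whenever $n$ is not a prime power and has a prime factor $p\geq5$. For instance, there are $\asymp X(\log X)^2$ characters of order $10$ and conductor at most $X$ for which the twist has rank $0$.

The curve $E:y^2+y=x^3-x$ has conductor $37$ and rank $1$. Its mod $p$ representation is surjective for every $p$ \cite{Serre}. So Theorem \ref{Main1} applies for every $n>1$ which is not a prime power, and Theorem \ref{Main2} applies for every odd square-free $n>1$. For instance, there are $\asymp X(\log X)^6$ cyclic fields $K$ of degree $105$ and conductor at most $X$ with $E(K)=E(\BQ)\cong\BZ$.

\end{document}
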